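\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sing}{SS}
\newcommand{\qp}{\mathbb Q_p}
\newcommand{\zp}{\mathbb Z_p}
\newcommand{\fp}{\mathbb F_p}
\newcommand{\cp}{\mathbb C_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\rig}{\mathrm{rig}}
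\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\mathbin{\widehat\otimes}}

\title[$p$-adic Langlands and the Hitchin fibration]{The $p$-adic Langlands correspondence for $\GL_n$\\ and the Hitchin fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Completed cohomology pairs families of $n$-dimensional Galois representations of a $p$-adic field $F$ with families of representations of $\GL_n(F)$. We attach to the latter a $\GL_n(F)$-stable singular support, made of Higgs fields on the Fargues--Fontaine curve. We prove that, above each point of characteristic $p$ of the family, the singular support lies in a single fibre of the Hitchin map, and that the local Galois representation determines this fibre. It follows that Hecke algebras modulo $p$ cover the Hitchin base. We also obtain a finiteness theorem of Manin--Mumford type for classical points.
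\end{abstract}

\maketitle

\section{Introduction}

\subsection{The semiclassical limit of the correspondence}\label{intro1}

Fix a prime $p$, a finite extension\footnote{We also allow a finite product of such fields. A representation of the Galois group $\GG_F$ then means one representation for each factor.} $F$ of $\qp$, and put $G=\GL_n(F)$. For $\GL_2(\qp)$, the $p$-adic local Langlands correspondence is a bijection, established for all $p$ by Colmez, Dospinescu and Pa\v{s}k\={u}nas \cite{CDP}. In general one has candidates of global origin. They are triples $(R,\rho,M)$, where $R$ is a complete noetherian local $\zp$-algebra with finite residue field, $\rho:\GG_F\to\GL_n(R)$ is continuous, and $M$ is an $R[G]$-module which is finitely generated over $R[[K]]$ for $K\subset G$ compact open. We call \emph{arithmetic family} either of the following.

$\bullet$ The patched module $M_\infty$ of \cite{6a}, over the ring $R_\infty$.

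$\bullet$ The completed homology of a definite unitary group with $p$-adic points $G$, at a sufficiently small tame level, localized at a non-Eisenstein ideal. Here $R$ is the localized Hecke algebra.

Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS} proved that the infinitesimal character of $M$ is given by the Sen weights of $\rho$. This has no direct meaning modulo $p$: the weights are unbounded functions, and the Lie algebra does not act. The purpose of this paper is to show that the relation survives at the points of characteristic $p$, where it takes place on the Fargues--Fontaine curve.

Let $C$ be a complete, algebraically closed, nontrivially valued field of characteristic $p$. Let $B$ be the ring attached to $C$ in \cite{FF} and let $X$ be the curve, so that $B^{\varphi=p^d}=H^0(X,\OO(d))$. The map $a\mapsto\log[a]$ is an isomorphism $1+\mm_C\cong B^{\varphi=p}$. If $\g$ is the Lie algebra over $\qp$ of a $p$-adic Lie group, a \emph{Higgs field} is an element of
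$$\Hom_{\rm cont}(\g,1+\mm_C)=\g^*\otimes_{\qp}B^{\varphi=p}.$$
For $G=\GL_n(F)$ we use the trace form\footnote{Up to a sign, which is fixed in \S\ref{proofmain}.} to view a Higgs field $\xi$ as a matrix with entries in $F\otimes B^{\varphi=p}$. Its characteristic polynomial $h(\xi)$ lies in the \emph{Hitchin base}
$$\mathcal A(C)=\{T^n+a_1T^{n-1}+\dots+a_n,\quad a_d\in F\otimes B^{\varphi=p^d}\}.$$
This is a Banach--Colmez space of dimension $[F:\qp]\frac{n(n+1)}2$, whereas an infinitesimal character depends on $[F:\qp]n$ parameters.

To a continuous homomorphism $x:R\to\OO_C$ we attach two objects.

$\bullet$ On the Galois side, a polynomial $P_x\in\mathcal A(C)$, which depends only on $x\circ\rho:\GG_F\to\GL_n(\OO_C)$ (\S\ref{defP}). It is the limit of the Sen polynomials of lifts of $(x\circ\rho)^{1/p^m}$, with roots multiplied by $p^m$.

$\bullet$ On the side of $G$, a $G$-stable set $\Sing_x(M)$ of Higgs fields, the \emph{singular support} of $M$ above $x$ (definition~\ref{defSS}). It depends only on $M/p$, and records how very small open subgroups of $G$, which are almost abelian, act on it.

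\begin{thm}\label{main}
Let $(R,\rho,M)$ be an arithmetic family.

{\rm (i)} If $\xi\in\Sing_x(M)$, then $h(\xi)=P_x$.

{\rm (ii)} Every Higgs field $\xi$ lies in $\Sing_x(M)$ for some $x$, after enlarging $C$.
\end{thm}

So, if we allow extensions of $C$, for every $P\in\mathcal A(C)$ we have
$$\bigcup_{x,\ P_x=P}\Sing_x(M)=h^{-1}(P).$$
The right-hand side does not involve the global choices that go into $M$.

Part (i) comes from theorem~\ref{general}, which holds for every $p$-adic Lie group. If $x$ factors through the residue field of $R$, then $P_x=T^n$, and the fibre is the global nilpotent cone. The other points of $\mathcal A(C)$ are only seen in families.

\begin{remar}
We do not construct a correspondence for $\GL_n(F)$, and we do not prove that the fibres of $M$ depend only on those of $\rho$. Theorem~\ref{main} is a statement about supports. We also do not prove that an individual $\Sing_x(M)$ is the whole fibre $h^{-1}(P_x)$, nor that it is non-empty for every $x$.
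\end{remar}

\subsection{Surjectivity}

The dimension of $\mathcal A$ is that of a Borel subgroup of $G$, which is also the expected dimension of the Hecke algebra modulo $p$. The next result gives a map behind this coincidence.

\begin{cor}\label{onto}
Let $(R,\rho,M)$ be an arithmetic family. Every $P\in\mathcal A(C)$ is equal to $P_x$ for some $x:R\to\OO_{C'}$, where $C'$ is an extension of $C$.
\end{cor}

In the second example this says that $P_x$ can be prescribed freely on automorphic Galois representations of characteristic $p$, with the tame level and the residual representation fixed.

\subsection{Classical points}

The arguments of \cite{CDP} use the density of locally algebraic vectors, and also the rigidity of subsets of a formal torus cut out by bounded power series. For a formal torus, Monsky \cite{Monsky} described the Zariski closures of sets of torsion points. We obtain a weaker statement of this kind for Hecke algebras.

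Say that $P\in\mathcal A(C)$ is \emph{isotrivial} if $P=t^nQ(T/t)$, with $t\in B^{\varphi=p}$ non-zero and $Q\in F[T]$ monic of degree $n$, different from $T^n$. Up to the choice of $Q$, these polynomials depend on a single parameter $t$.

\begin{thm}\label{MM}
Let $(R,\rho,M)$ be an arithmetic family of the second kind, and let $I$ be an ideal of $R$. Suppose that there is no $x:R/I\to\OO_C$, for any $C$, such that $P_x$ is isotrivial. Then $\Spec R/I$ contains only finitely many classical points of each algebraic weight, all levels at $p$ taken together.
\end{thm}

\subsection{Earlier work}

The passage from the centre of the enveloping algebra to modules modulo $p$ goes back to Ardakov and Wadsley \cite{AW}, and was used in \cite{DPS2}. The closest work is that of Sorgdrager \cite{Sor}. For a single Banach representation of $\GL_2(F)$ or of its inner form, he takes the symbols of the Casimir elements at the radii $p^{-1/p^m}$. This gives an ideal of the graded Iwasawa algebra, which extends the one in \cite{BHHMS}, and he raises the question of treating patched families. We use the same radii, and lemma~\ref{AR}(i) is a form of his torsion-freeness statement. The difference is that we keep whole functions in place of their leading terms. This gives exact equations, which are $G$-equivariant and make sense in families.

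Our definition of the singular support is modelled on wave front sets and microlocalized vectors \cite{MW,NV}. Lemma~\ref{tilt} uses the extraction of $p$-power roots familiar from tilting \cite{Scholze}. The Galois side rests on the Tate--Sen method \cite{Tate,Sen,BC}; versions of it in which $p$ is not inverted appear in \cite{CC,Porat}. Higgs bundles on $X$ are studied by Fong \cite{Fong}. Finally, theorem~\ref{main} resembles the matching of $p$-curvatures in the geometric Langlands correspondence in characteristic $p$ \cite{BB}, but we use this only as an analogy.

\section{Limits of Sen polynomials}

\subsection{Overview of the construction}\label{overview2}

We may assume here that $F$ is a field. Let $I_F$ be its inertia group and $\breve F$ the completion of its maximal unramified extension. The letter $c$ denotes positive constants which may change from line to line.

Let $W=W(k)$ with $k$ finite, and let $S=W[[s_1,\dots,s_e]]$. Let $\varphi$ be the lift of Frobenius to $S$ with $\varphi(1+s_i)=(1+s_i)^p$. For $0<\mu\le1$ let $v_\mu$ be the Gauss valuation with $v_\mu(p)=1$ and $v_\mu(s_i)=\mu$. Put $\|\cdot\|_\mu=p^{-v_\mu}$, let $A_\mu$ be the completion of $S[1/p]$, and let $S^\rig=\bigcap_\mu A_\mu$. If $p\mu\le1$, then
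\begin{equation}\label{phinorm}
v_\mu(\varphi(f))\ge v_{p\mu}(f)\ge v_\mu(f).
\end{equation}

\begin{defi}
Let $d\ge1$. We say that $f\in S^\rig$ is \emph{$d$-negligible} if $\|f\|_\mu=O(\mu^{1/2-d})$ as $\mu\to0$. We say that $f$ is \emph{$d$-homogeneous} if $\varphi(f)-p^df$ is $d$-negligible.
\end{defi}

Each normalization $v$ of the valuation of $C$ gives a valuation $w$ on $B$, with $w(\sum p^i[a_i])=\inf(i+v(a_i))$. The ring $B$ is complete for this family of valuations, and each of them is finite on non-zero elements \cite{FF}.

A continuous $x:S\to\OO_C$ has a $\varphi$-equivariant lift $[x]:S\to W(\OO_C)$, sending $1+s_i$ to $[1+x(s_i)]$. It extends to $S^\rig\to B$, and
\begin{equation}\label{evalnorm}
w([x](f))\ge v_\mu(f)\quad\text{if }\mu\le\min(1,v(x(s_1)),\dots,v(x(s_e))).
\end{equation}

\begin{lem}\label{symbol}
If $f$ is $d$-homogeneous, then the limit
$$\sigma_f(x)=\lim_{m\to\infty}p^{md}\,[x^{1/p^m}](f)$$
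exists and lies in $B^{\varphi=p^d}$. If $f$ is $d$-negligible, then it is $d$-homogeneous and $\sigma_f=0$.
\end{lem}

\begin{proof}
Call $b_m$ the $m$-th term. Then $b_m-b_{m+1}=p^{md}[x^{1/p^{m+1}}](\varphi(f)-p^df)$, so $w(b_m-b_{m+1})\ge m/2-c$ by \eqref{evalnorm}. Moreover $\varphi(b_{m+1})=p^db_m$. The last assertion follows from \eqref{phinorm} and \eqref{evalnorm}.
\end{proof}

Let $\chi$ be the cyclotomic character and let $\rho:I_F\to\GL_n(S)$ be continuous. The Sen operator of $\rho$ is the unique $\Theta\in M_n(A_\mu\wt_{\qp}\cp)$ for which there is $U\in\GL_n(A_\mu\wt\cp)$ with
$$\rho(g)\,g(U)=\exp(\log\chi(g)\,\Theta)\,U$$
for all $g$ in an open subgroup \cite{Sen}, \cite[\S4.1]{BC}. By uniqueness it is compatible with change of coefficients and with algebraic representations of $\GL_n$. Put
$$N_d(\rho)=\tr\Theta^d\in S^\rig\wt_{\qp}\breve F.$$
The notions above extend in the obvious way to this ring, with $\varphi$ acting on $S^\rig$.

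We will show that $N_d(\rho)$ is $d$-homogeneous. The operator $\Theta$ has size about $\mu^{-1}$, and differentiating $\tr\Theta^d$ removes one factor $\Theta$. So the derivatives of $N_d(\rho)$ are negligible. Representations of $I_F$ deform without obstruction, so $N_d(\rho)$ depends only on $\rho$ modulo $p$, up to negligible terms. Modulo $p$, the Frobenius twist is the Adams operation, which multiplies Sen weights by $p$.

\subsection{The cyclotomic tower}

Let $E$ be a finite extension of $\breve F$ containing $\mu_{2p}$, with absolute ramification index $e_E$. Then $E_\infty=E(\mu_{p^\infty})$ is a totally ramified $\zp$-extension. Let $\gamma$ generate its Galois group, and let $E_m$ be the layer of degree $p^m$. Let $R_m:\widehat E_\infty\to E_m$ be the normalized trace. We use three results of Tate \cite[\S\S3.1, 3.2]{Tate}.

$\bullet$ The different of $E_{j+1}/E_j$ has valuation $1+O(p^{-j})$.

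$\bullet$ The map $p^{-1}\Tr_{E_{j+1}/E_j}$ lowers valuations by at most $cp^{-j}$.

$\bullet$ Each finite extension of $E_\infty$ has elements of trace $1$ and of valuation arbitrarily close to $0$.

\begin{lem}\label{tate}
There is $c\ge1$ such that, with $\varepsilon_m=c(m+1)p^{-m}$, the following holds for all $m$. The map $\gamma-1$ is bijective on $\ker R_m$, and both $R_m$ and $(\gamma-1)^{-1}$ lower valuations by at most $\varepsilon_m$.
\end{lem}

\begin{proof}
By the second fact, $R_j$ lowers valuations by at most $cp^{-j}$. An element of $E_\infty\cap\ker R_m$ is the sum of its images under $R_j-R_{j-1}$, for $j>m$. So it is enough to invert $\gamma-1$ on $Y_j=\ker\Tr_{E_j/E_{j-1}}$ with a loss of at most $cjp^{-j}$.

The ring $\zp[\gamma]$ acts on $Y_j$ through $\zp[\zeta]$, with $\zeta$ of order $p^j$, and its elements do not lower valuations. Up to a unit of $\zp[\zeta]$, we have
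\begin{equation}\label{cyclo}
\frac p{\zeta-1}=(\zeta^{p^{j-1}}-1)^{p-2}\prod_{i=0}^{j-2}(\zeta^{p^i}-1)^{p-1}.
\end{equation}
Let $\ell_i$ be the ramification break of $E_{i+1}/E_i$. The first fact gives $\ell_i\ge\frac{e_Ep^{i+1}}{p-1}-c$. All lifts to $E_j$ of a generator of $\Gal(E_{i+1}/E_i)$ generate the same group. Hence, by \cite[IV, prop.~3]{SerreCL}, $\gamma^{p^i}$ lies in the $\ell_i$-th lower ramification group of $E_j/E$. So $\gamma^{p^i}-1$ raises valuations on $E_j$ by at least $\ell_i/(e_Ep^j)$. Adding up, the operator \eqref{cyclo} raises them by at least $1-cjp^{-j}$. Dividing by $p$ gives the result.
\end{proof}

\subsection{The size of the Sen operator}

\begin{prop}\label{size}
Let $\rho:I_F\to\GL_n(S)$ be continuous.

{\rm (i)} For all $\delta>0$ we have $\|\Theta\|_\mu=O(\mu^{-1-\delta})$.

{\rm (ii)} The partial derivatives of $N_d(\rho)$ are $d$-negligible.

{\rm (iii)} If $\rho$ is block triangular, with diagonal blocks $\rho'$ and $\rho''$, then $N_d(\rho)=N_d(\rho')+N_d(\rho'')$.
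\end{prop}

\begin{proof}
Choose $E$ as above such that $\rho|_{\GG_E}$ is trivial modulo the maximal ideal of $S$. Write $A=A_\mu$, and $v$ for the valuation of $A\wt\cp$. Then $v(\rho(g)-1)\ge\mu$ on $\GG_E$. We will modify this cocycle by matrices $U$ with $v(U-1)>0$.

Let $H=\GG_{E_\infty}$. Take an open subgroup $H'\subset H$ on which the cocycle is $1$ modulo $p^N$, and an element $\alpha$ fixed by $H'$, of trace $1$ and valuation $\ge-\mu/4$. The matrix $\sum_{g\in H/H'}\rho(g)g(\alpha)$ is $1$ modulo valuation $3\mu/4$, and it makes the cocycle trivial modulo $p^{N-1}$ on $H$. Repeating this, we reach a cocycle $g\mapsto Z_g$ which is trivial on $H$. It has entries in $A\wt\widehat E_\infty$, and $v(Z_\gamma-1)\ge\mu/2$.

Let $m$ be minimal with $\varepsilon:=\varepsilon_m\le\mu/8$. Then $p^m=O(\mu^{-1-\delta})$. Put $a=3\mu/8$ and write $Z_\gamma=1+P+Q$, where $P$ has entries in $A\wt E_m$ and $R_m(Q)=0$. We have $v(P)\ge a$ and $b:=v(Q)\ge a$. Let $V=(1-\gamma)^{-1}Q$, so that $v(V)\ge b-\varepsilon$. Then
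$$(1+V)^{-1}Z_\gamma\,\gamma(1+V)=1+(1+V)^{-1}\bigl(P+(P+Q)\gamma(V)\bigr)$$
differs from $1+P$ by a matrix of valuation $\ge a+b-\varepsilon$. The new $P$ therefore still has valuation $\ge a$, and the new $Q$ has valuation $\ge b+a-2\varepsilon\ge b+\mu/8$. In the limit we may assume that $Q=0$.

Now $\gamma$ acts on $D=(A\wt E_m)^n$ by $y\mapsto Z_\gamma\gamma(y)$, and $\gamma-1$ raises valuations on $D$ by at least $1/(e_Ep^m)$. So $\Theta_0=\log\gamma/\log\chi(\gamma)$ converges and has norm $\le cp^m$. It is $A\wt E_m$-linear, because $\gamma^{p^m}$ is. We have $\Theta=U\Theta_0U^{-1}$, where $U$ is the product of our changes of basis. This proves (i). If $\rho$ is block triangular, so are all the matrices used, and this proves (iii).

For (ii), let $\partial=\partial/\partial s_i$, which has norm $\le p$ on $A$. View $\gamma$ as an endomorphism of the free $A\wt E$-module $D$, of rank $np^m$. Then $\Tr_D(\Theta_0^d)=p^mN_d(\rho)$. Also, $\partial\gamma\cdot\gamma^{-1}$ is multiplication by the matrix $\partial Z_\gamma\cdot Z_\gamma^{-1}$. The identity $\partial\Tr f(\gamma)=\Tr(f'(\gamma)\partial\gamma)$, for $f=\log^d$, gives
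$$\partial N_d(\rho)=\frac d{\log\chi(\gamma)}\,R_0\bigl(\tr(\Theta_0^{d-1}\,\partial Z_\gamma\cdot Z_\gamma^{-1})\bigr),$$
since $R_0=p^{-m}\Tr_{E_m/E}$ on $E_m$. The norm of $R_0$ does not depend on $m$, so the right-hand side has norm $\le c\|\Theta_0\|^{d-1}$. We conclude by taking $\delta=1/(2d)$.
\end{proof}

\subsection{Congruences and Frobenius}

The group $I_F$ has cohomological dimension $1$, so it is a projective profinite group \cite[I.5.9, II.3.3]{SerreCG}. Thus a continuous representation of $I_F$ over a quotient of $S$ lifts to $S$. If it is block triangular, the lift can be taken block triangular.

\begin{lem}\label{congr}
Let $\rho_1,\rho_2:I_F\to\GL_n(S)$ be congruent modulo a proper ideal $I=(r_1,\dots,r_l)$. Let $\mu\le1/2$, and let $y$ be a norm-decreasing homomorphism from $A_\mu$ to a $\qp$-Banach algebra, with $\|y(r_j)\|\le p^{-1}$ for all $j$. Then
$$\|y(N_d(\rho_2)-N_d(\rho_1))\|\le c\mu^{1/2-d},$$
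where $c$ depends neither on $\mu$ nor on $y$.
\end{lem}

\begin{proof}
The map $S[[u_1,\dots,u_l]]\to S\times_{S/I}S$ sending $u_j$ to $(0,r_j)$ is surjective. Lift $(\rho_1,\rho_2)$ to a representation $\rho'$ over $S[[u]]$, and write $N_d(\rho')=\sum_\nu f_\nu u^\nu$. Proposition~\ref{size}(ii) for $\rho'$ shows that, for $\nu\neq0$,
$$\|f_\nu\|_\mu\le c\,|\nu|\,p^{\mu|\nu|}\mu^{1/2-d},\qquad\text{where }|\nu|=\nu_1+\dots+\nu_l.$$
Now $N_d(\rho_2)-N_d(\rho_1)=\sum_{\nu\ne0}f_\nu r^\nu$, and $|\nu|p^{-|\nu|/2}$ is bounded.
\end{proof}

\begin{prop}\label{homog}
For $\rho:I_F\to\GL_n(S)$ continuous, $N_d(\rho)$ is $d$-homogeneous.
\end{prop}

\begin{proof}
Apply lemma~\ref{congr} with $I=(p)$ and $y$ the identity. It shows that the class of $N_d(\rho)$ modulo $d$-negligible elements depends only on the reduction $\bar\rho$ of $\rho$ modulo $p$. We get a function on representations of $I_F$ on finite free $S/p$-modules, and it is additive in exact sequences by proposition~\ref{size}(iii).

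Express $\sum x_i^p$ in the elementary symmetric functions. This gives representations $V_1,V_2$ of $\GL_n$ over $\mathbb Z$ whose characters differ by $\sum x_i^p$. In the Grothendieck group of $\GL_n$ over $\fp$, the class $[V_1]-[V_2]$ is the Frobenius twist of the standard representation. Composed with $\bar\rho$, this twist is the reduction of $\varphi\circ\rho$. Hence, up to a $d$-negligible element,
$$\varphi(N_d(\rho))=N_d(\varphi\circ\rho)\equiv N_d(V_1\circ\rho)-N_d(V_2\circ\rho)=p^dN_d(\rho).$$
The last equality is a polynomial identity in $\Theta$, invariant under conjugation, and it is clear for diagonal matrices.
\end{proof}

\subsection{The polynomial $P_x$}\label{defP}

Let $\rho:\GG_F\to\GL_n(R)$ and $x:R\to\OO_C$ be as in the introduction. Choose a surjection $S\to R$ and a lift $\tilde\rho$ of $\rho|_{I_F}$ to $S$. For a continuous linear form $\lambda:\breve F\to\qp$, the function $f=\lambda(N_d(\tilde\rho))$ is $d$-homogeneous. We write $\sigma_{d,\lambda}(x)$ for $\sigma_f(x)$.

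\begin{lem}
$\sigma_{d,\lambda}(x)$ depends only on $x\circ\rho$ and on the restriction of $\lambda$ to $F$.
\end{lem}

\begin{proof}
Let $(S_1,\tilde\rho_1,x_1)$ and $(S_2,\tilde\rho_2,x_2)$ satisfy $x_1\circ\tilde\rho_1=x_2\circ\tilde\rho_2$. After enlarging $W$, we may replace both rings by $S=S_1\wt_WS_2$, with $x=x_1\otimes x_2$. Then $\tilde\rho_1\equiv\tilde\rho_2$ modulo $I=\ker x$, and $[x^{1/p^m}](I)\subset pW(\OO_C)$. By \eqref{evalnorm} and lemma~\ref{congr}, the $m$-th terms of the two limits differ by an element of valuation $\ge m/2-c$. This proves the independence of the choices.

Let $g\in\GG_F$ lift Frobenius and let $A\in\GL_n(S)$ lift $\rho(g)$. Then $\tau\mapsto A\tilde\rho(g^{-1}\tau g)A^{-1}$ is another lift of $\rho|_{I_F}$, and its $N_d$ is $g(N_d(\tilde\rho))$. So $\sigma_{d,\lambda\circ(g-1)}=0$. The map $g-1:\breve F\to\breve F$ is surjective with kernel $F$, so every form vanishing on $F$ has the shape $\lambda\circ(g-1)$.
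\end{proof}

Hence there is a unique $\sigma_d(x)\in F\otimes B^{\varphi=p^d}$ with $\lambda(\sigma_d(x))=\sigma_{d,\lambda}(x)$ for all $\lambda$.

\begin{defi}
$P_x\in\mathcal A(C)$ is the monic polynomial of degree $n$ whose first $n$ power sums are $\sigma_1(x),\dots,\sigma_n(x)$.
\end{defi}

If $x$ factors through the residue field of $R$, we can compute with $S=W$, and we find $P_x=T^n$.

\section{Singular supports}

\subsection{Definition and overview of the proof}

Until \S\ref{proofmain}, $G$ is any $p$-adic Lie group, with Lie algebra $\g$. The ring $R$ is as before, and $M$ is a finitely generated $R[[K]]$-module, for some compact open $K\subset G$. We put $\overline M=M/p$. Shrinking $K$, we assume that $K=\exp(\kk)$ is uniform, with $[\kk,\kk]\subset p^2\kk$, and we put $K_m=\exp(p^m\kk)$. For a subgroup $K'$ of $K$, we let $I(K')\overline M$ be the span of the $(g-1)\overline M$, for $g\in K'$.

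Let $R^\flat$ be the direct limit of $R/p$ under Frobenius. Let $R^\flat[\g]$ be the group algebra of the abstract abelian group $\g$; it is a perfect ring. For $f=\sum r_i[X_i]$ in $R^\flat[\g]$ put
$$f_m=\sum r_i^{p^m}\exp(p^mX_i)\in(R/p)[K].$$
This sequence is well defined for $m\gg0$, and $(f^p)_m=f_{m+1}$. For a lattice $\mathfrak a\subset\g$ and an open ideal $\mathfrak c\subset R/p$, let $J(\mathfrak a,\mathfrak c)$ be the set of $f$ such that
$$f_m\overline M\subset I(\exp(p^m\mathfrak a))\overline M+\sum_{r\in\mathfrak c}r^{p^m}\overline M\qquad\text{for all }m\gg0.$$
A continuous $x:R\to\OO_C$ and a Higgs field $\xi:\g\to1+\mm_C$ define a homomorphism $\eta_{x,\xi}:R^\flat[\g]\to\OO_C$.

\begin{defi}\label{defSS}
We have $\xi\in\Sing_x(M)$ if, for every $N$, there are $\mathfrak a$ and $\mathfrak c$ such that $v(\eta_{x,\xi}(f))\ge N$ for all $f\in J(\mathfrak a,\mathfrak c)$.
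\end{defi}

This does not depend on $K$. The singular support of a quotient of $M$ is contained in that of $M$. If the action of $K$ extends to an $R$-linear action of $G$, then $\Ad(g)$ maps $J(\mathfrak a,\mathfrak c)$ to $J(\Ad(g)\mathfrak a,\mathfrak c)$, so $\Sing_x(M)$ is $G$-stable.

Choose a surjection $S\to R$ as in \S\ref{overview2}. Let $D(K)$ be the algebra of locally analytic distributions, and put
$$M^\an=(S^\rig\wt D(K))\otimes_{S[[K]]}M=(R^\rig\wt D(K))\otimes_{R[[K]]}M.$$
If $z\in U(\g)$ has degree $\le d$, let $\bar z\in{\rm Sym}^d\g$ be its symbol. Its value $\bar z(\xi)$ at $\xi\in\g^*\otimes B^{\varphi=p}$ lies in $B^{\varphi=p^d}$.

\begin{thm}\label{general}
Assume that $M$ has no $p$-torsion. Let $d\ge 1$, let $z\in U(\g)$ have degree $\le d$, and let $f\in S^\rig$ be $d$-homogeneous. If $z-f$ kills $M^\an$, then $\bar z(\xi)=\sigma_f(x)$ for all $x$ and all $\xi\in\Sing_x(M)$.
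\end{thm}

The hypothesis is in characteristic $0$, while $\Sing_x(M)$ only sees $\overline M$. At a fixed radius, reduction modulo $p$ detects the norm of an operator only when this norm is larger than $|p|$. However, our sequences of operators have $p$-power roots modulo $p$, obtained by shifting $m$, and we can compare norms on a high root. This gives a comparison to any precision (lemma~\ref{tilt}). We then approximate $p^{md}(z-f)$ by such sequences.

\subsection{Filtrations}

We have $S=W[[\zp^e]]$, so $\Lambda=S[[K]]$ is the Iwasawa algebra of $K\times\zp^e$. Let $\g'=\g\oplus\qp^e$ be the Lie algebra of this group and $\kk'=\kk\oplus\zp^e$. Let $\mathfrak b$ be the augmentation ideal of $\Lambda$, and let $\mm=(p,\mathfrak b)$. For $0<\mu\le1$ put
$${\rm Fil}^a_\mu M=\sum_{i+\mu j\ge a}p^i\mathfrak b^jM,$$
and let $v_\mu$ be the associated valuation on $M$. For $M=\Lambda$ these are the valuations of \cite[\S4]{ST}. The ring $S^\rig\wt D(K)$ is the inverse limit of the completions $\Lambda_\mu$ of $\Lambda[1/p]$.

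For $a\in\Lambda$, let $d_\mu(a)$ be the largest $t\in[0,\infty]$ such that $v_\mu(ay)\ge v_\mu(y)+t$ for all $y\in M$. Define $\bar d(a)$ in the same way, using the $\mathfrak b$-adic valuation on $\overline M$.

\begin{lem}\label{AR}
Assume that $M$ has no $p$-torsion. There is $c$ such that, if $c\mu\le1$:

{\rm (i)} $v_\mu(py)=1+v_\mu(y)$ for all $y\in M$;

{\rm (ii)} $\min(\mu\bar d(a),1-c\mu)\le d_\mu(a)\le\mu\bar d(a)$ for all $a\in\Lambda$.
\end{lem}

\begin{proof}
The ring $\Lambda$ is $\mm$-adically complete with noetherian graded ring, so the Artin--Rees property holds \cite[ch.~II]{LvO}. Thus there is $c\ge1$ with
\begin{equation}\label{artin}
pM\cap\mathfrak b^jM\subset p\,\mm^{j-c}M\subset p\,{\rm Fil}_\mu^{\mu j-c\mu}M\qquad\text{for all }j.
\end{equation}
We have ${\rm Fil}^t_\mu M=\mathfrak b^jM+p\,{\rm Fil}_\mu^{t-1}M$, where $j=\lceil t/\mu\rceil$. So \eqref{artin} gives $pM\cap{\rm Fil}^t_\mu M=p\,{\rm Fil}_\mu^{t-1}M$, which is (i).

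The valuation $v_\mu$ induces $\mu$ times the $\mathfrak b$-adic valuation on $\overline M$. This gives the upper bound in (ii). For the lower bound, let $y\in\mathfrak b^jM$ and let $i\le\bar d(a)$ be a natural number. Then $ay\in\mathfrak b^{j+i}M+(pM\cap\mathfrak b^jM)$, and we apply \eqref{artin}.
\end{proof}

From now on $M$ has no $p$-torsion. By (i), for $\mu$ small, $v_\mu$ extends to $M[1/p]$. The completion $M_\mu$ is a $\Lambda_\mu$-module, and $d_\mu$ extends to $\Lambda_\mu$ as the operator valuation, with $d_\mu\ge v_\mu$. An element which kills $M^\an$ kills $M_\mu$.

\subsection{Passing from characteristic $0$ to characteristic $p$}

Put $\mu_m=p^{-m}$. Let $\varphi$ be the automorphism $a[X]\mapsto\varphi(a)[pX]$ of $W[\g']$. For $\Phi=\sum a_i[X_i]\in W[\g']$ and $m\gg0$, let
$$\Phi_m=\sum\varphi^m(a_i)\exp(p^mX_i)\in\Lambda.$$
Modulo $p$ this agrees with the previous notation, through the natural map $k[\g']\to R^\flat[\g]$. For $\Phi\in W[\g']$ and $\phi\in k[\g']$ put
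$$D(\Phi)=\liminf_m d_{\mu_m}(\Phi_m),\qquad\overline D(\phi)=\liminf_m\mu_m\bar d(\phi_m).$$

The binomial formula shows that, for $X\in\kk'$ and $j\ge m$,
\begin{equation}\label{binom}
v_{\mu_m}(\exp(p^jX)-1)\ge\max(1,j-m).
\end{equation}
By the Campbell--Hausdorff formula, $\exp(p^mX)\exp(p^mY)$ and $\exp(p^m(X+Y))$ differ by an element of $\exp(p^{2m-c}\kk')$. Therefore
\begin{equation}\label{almostmult}
v_{\mu_m}\bigl((\Phi\Psi)_m-\Phi_m\Psi_m\bigr)\to\infty.
\end{equation}
It follows that $D(\Phi\Psi)\ge D(\Phi)+D(\Psi)$. Clearly $D(\Phi+\Psi)\ge\min(D(\Phi),D(\Psi))$, and $\overline D(\phi^p)=p\overline D(\phi)$. If $\phi$ is the reduction of $\Phi$, lemma~\ref{AR} gives
\begin{equation}\label{compare}
D(p\Phi)=1+D(\Phi),\qquad\min(\overline D(\phi),1)\le D(\Phi)\le\overline D(\phi).
\end{equation}

Let $\xi\in\Sing_x(M)$, and let $\eta:k[\g']\to\OO_C$ be induced by $\eta_{x,\xi}$. Let $[\eta]:W[\g']\to W(\OO_C)$ be the $\varphi$-equivariant lift of $\eta$, which sends $[X]$ to the Teichm\"uller lift of $\eta([X])$.

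\begin{lem}\label{tilt}
For a suitable normalization of $v$, we have $v(\eta(\phi))\ge\overline D(\phi)$ for all $\phi\in k[\g']$, and
$$w([\eta](\Phi))\ge D(\Phi)\qquad\text{for all }\Phi\in W[\g'][1/p].$$
\end{lem}

\begin{proof}
Choose $\mathfrak a$ and $\mathfrak c$ as in definition~\ref{defSS}, for $N=1$. In $\Lambda/p$, the ideal $\mathfrak b^{p^j\dim\g'}$ is contained in the ideal generated by $g-1$, for $g\in\exp(p^j\kk')$. So there is $t_0>0$ such that $\overline D(\phi)>t_0$ implies that $\phi$ maps into $J(\mathfrak a,\mathfrak c)$, and hence that $v(\eta(\phi))\ge1$. Applying this to $\phi^{p^i}$, for $i\in\mathbb Z$, gives $v(\eta(\phi))\ge\overline D(\phi)/(pt_0)$. We multiply $v$ by $pt_0$.

For the second assertion we may assume that $\Phi\in W[\g']$. We show by induction on $N$ that $w([\eta](\Phi))\ge\min(D(\Phi),N)$. This is clear for $N=0$. Assume it for $N$, and let $t=\min(D(\Phi),N+1)$. The reduction $\phi$ of $\Phi$ satisfies $\overline D(\phi)\ge t$. Choose $l$ with $p^l\ge t$, and choose $\Psi\in W[\g']$ lifting $\phi^{1/p^l}$. Since $t/p^l\le1$, we get from \eqref{compare} and from the first assertion
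$$D(\Psi)\ge t/p^l,\qquad w([\eta](\Psi))\ge t/p^l.$$
Thus $D(\Psi^{p^l})\ge t$ and $w([\eta](\Psi^{p^l}))\ge t$. Write $\Phi=\Psi^{p^l}+p\Phi'$. Then $D(\Phi')\ge t-1$, so $w([\eta](\Phi'))\ge t-1$ by induction. Hence $w([\eta](\Phi))\ge t$.
\end{proof}

\subsection{Proof of theorem~\ref{general}}

Normalize $v$ as in lemma~\ref{tilt}. Consider sequences $a=(a_m)_{m\gg0}$ with $a_m\in\Lambda_{\mu_m}$. For $\beta\in B$, write $a\rightsquigarrow\beta$ if for every $N$ there is $\Phi\in W[\g'][1/p]$ such that
$$\liminf_m v_{\mu_m}(a_m-\Phi_m)\ge N\qquad\text{and}\qquad w(\beta-[\eta](\Phi))\ge N.$$
Such a sequence is bounded. By \eqref{almostmult}, the relation $\rightsquigarrow$ is therefore compatible with products, as well as with $\qp$-linear combinations.

Suppose that $a\rightsquigarrow\beta$ and that each $a_m$ kills $M_{\mu_m}$. Then $D(\Phi)\ge N$ for $\Phi$ as above, so $w(\beta)\ge N$ by lemma~\ref{tilt}. As $N$ is arbitrary, $\beta=0$. We apply this to $a_m=p^{md}(z-f)$. It remains to check that
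$$(p^{md}z)\rightsquigarrow\bar z(\xi)\qquad\text{and}\qquad(p^{md}f)\rightsquigarrow\sigma_f(x).$$

Let $X\in\kk$. In $\Lambda_{\mu_m}$ we have $p^mX=\log(\exp(p^mX))$, and by \eqref{binom} the series converges uniformly in $m$. Taking for $\Phi$ its truncations in the variable $[X]-1$, we get $(p^mX)\rightsquigarrow\log[\xi(X)]$. Also $(p^m)\rightsquigarrow0$. The first relation follows.

For the second, let $f'=p^df-\varphi(f)$, which is $d$-negligible. For $m\ge j\ge0$,
$$p^{md}f-p^{jd}\varphi^{m-j}(f)=\sum_{i=j+1}^m p^{(i-1)d}\varphi^{m-i}(f').$$
By \eqref{phinorm}, the $i$-th term has $v_{\mu_m}\ge(i-1)d+v_{\mu_i}(f')\ge i/2-c$. Choose a polynomial $\Psi$ in $s_1,\dots,s_e$ with $v_{\mu_j}(p^{jd}f-\Psi)\ge j$. View it in $W[\g'][1/p]$ and put $\Phi=\varphi^{-j}(\Psi)$. Then $\Phi_m=\varphi^{m-j}(\Psi)$, so
$$v_{\mu_m}(p^{md}f-\Phi_m)\ge j/2-c\qquad\text{for all }m\ge j.$$
On the other hand $[\eta](\Phi)=[x^{1/p^j}](\Psi)$, and $v(x(s_i))\ge\overline D(s_i)\ge1$. By \eqref{evalnorm}, $[\eta](\Phi)$ differs from $p^{jd}[x^{1/p^j}](f)$ by an element of valuation $\ge j$. Letting $j\to\infty$ gives the second relation. \qed

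\subsection{Proof of theorem~\ref{main}(i)}\label{proofmain}

Let $(R,\rho,M)$ be an arithmetic family. Then $M$ has no $p$-torsion. We use the following result \cite[\S1.3 and \S9]{DPS}.\footnote{The statement for the whole of $M^\an$ is the one from which the statements about fibres are deduced there; see the discussion after \cite[th.~1.1]{DPS}.} The centre of $U(\g)$ acts on $M^\an$ through a character with values in $R^\rig$. Under the Harish-Chandra isomorphism, this character is given by the Sen weights of $\rho$, up to a sign and a constant translation which depend only on normalizations. We identify $Y\in M_n(F)$ with the form $X\mapsto\pm\Tr_{F/\qp}\tr(YX)$, using the same sign.

Let $a\in F$ and $1\le d\le n$. By symmetrization there is a central $z\in U(\g)$ of degree $\le d$ with $\bar z(Y)=\Tr_{F/\qp}(a\tr Y^d)$. The graded map of the Harish-Chandra isomorphism is restriction to diagonal matrices. So $z$ acts on $M^\an$ as $\Tr_{F/\qp}(aN_d(\rho))$ plus an $R[1/p]$-linear combination of products $\prod_i\Tr_{F/\qp}(a_iN_{d_i}(\rho))$ with $\sum d_i<d$.

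Choose $S$ and $\tilde\rho$ as in \S\ref{defP}, and extend the forms $\Tr_{F/\qp}(a\,\cdot)$ and $\Tr_{F/\qp}(a_i\,\cdot)$ continuously to $\breve F$. Lifting the coefficients to $S[1/p]$, we obtain $f\in S^\rig$ such that $z-f$ kills $M^\an$. The main term of $f$ is $d$-homogeneous by proposition~\ref{homog}. The other terms are $d$-negligible by proposition~\ref{size}(i). For $\xi\in\Sing_x(M)$, theorem~\ref{general} now gives
$$\Tr_{F/\qp}(a\tr\xi^d)=\Tr_{F/\qp}(a\,\sigma_d(x)).$$
This holds for all $a$, so $\tr\xi^d=\sigma_d(x)$ for $1\le d\le n$. Hence $h(\xi)=P_x$. \qed

\section{Points of the singular support}

In this chapter we prove theorem~\ref{main}(ii), corollary~\ref{onto} and theorem~\ref{MM}. Both theorems are proved by constructing points of the singular support, with the help of the following criterion.

\subsection{A criterion}

Assume that $\overline M$ is finitely generated over $\fp[[K]]$. For $l\ge0$, let $J_l$ be the set of $f\in R^\flat[\g]$ such that $f_m\overline M\subset I(K_{m+l})\overline M$ for all $m\gg0$. Then $f\in J_0$ if and only if $f^{p^l}\in J_l$.

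\begin{lem}\label{crit}
Let $\eta:R^\flat[\g]\to\OO_C$ be a ring homomorphism with $v(\eta(f))\ge1$ for all $f\in J_0$. Then $\eta=\eta_{x,\xi}$ with $\xi\in\Sing_x(M)$.
\end{lem}

\begin{proof}
We have $v(\eta(f))\ge p^l$ on $J_l$. Let $\mm_K$ be the maximal ideal of $\fp[[K]]$. As $\overline M/\mm_K$ is finite, there is $a$ with $\mm_R^a\overline M\subset\mm_K\overline M$. Since $R$ commutes with $K$, we get $\mm_R^{aj}\overline M\subset\mm_K^j\overline M$ for all $j$. Let $\mathfrak c=\mm_R^{ap^l\dim\g}$. Then $r^{p^m}\overline M\subset I(K_{m+l})\overline M$ for $r\in\mathfrak c$, so $J(p^l\kk,\mathfrak c)=J_l$. This set contains $\mathfrak c$ and the elements $[X]-1$, for $X\in p^l\kk$. So $\eta$ comes from a continuous $x$ and a Higgs field $\xi$, and definition~\ref{defSS} is satisfied.
\end{proof}

\subsection{Proof of theorem~\ref{main}(ii)}

An arithmetic family has an $R[[K]]$-quotient which is non-zero, finite and free over $\fp[[K]]$. In the second case we take $\overline M$. In the first, $M$ is finite projective over $S_\infty[[K]]$, where $S_\infty$ is the ring of patching variables \cite[\S2]{6a}, and we divide by the maximal ideal of $S_\infty$. We may replace $M$ by this quotient.

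Normalize $v$ so that $v(\xi(X)-1)\ge1$ for $X\in\kk$. Let $\OO_m$ be the quotient of $\OO_C$ by the elements of valuation $\ge p^m$. The map $X\mapsto\exp(p^mX)$ is an isomorphism $\kk/p^m\kk\cong K_m/K_{2m}$. So $\exp(p^mX)\mapsto\xi(X)$ defines a character $K_m\to\OO_m^\times$. Put
$$N_m=\OO_m\otimes_{\fp[[K_m]]}M.$$
This is a non-zero finite free $\OO_m$-module, on which $R$ acts.

For $a=\sum c_i\otimes r_i\in\OO_C\otimes_{\fp}R^\flat$, let $u_m(a)\le p^m$ be the least valuation of a matrix entry of $\sum c_ir_i^{p^m}$ acting on $N_m$. Let $u(a)=\liminf u_m(a)$. Then
$$u(a+b)\ge\min(u(a),u(b)),\qquad u(ab)\ge u(a)+u(b),\qquad u(1)=0,$$
and $u(\alpha a)=v(\alpha)+u(a)$ for $\alpha\in\OO_C$. So $u$ makes $C\otimes R^\flat$ a seminormed $C$-algebra with non-zero completion. Its spectrum is non-empty \cite[th.~1.2.1]{Berk}. We obtain an extension $C'$ of $C$ and an $\OO_C$-algebra map $\theta:\OO_C\otimes R^\flat\to\OO_{C'}$ with $v\circ\theta\ge u$.

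Extend $\xi$ to a homomorphism $R^\flat[\g]\to\OO_C\otimes R^\flat$, and let $\eta=\theta\circ\xi$. Let $f\in J_0$, and choose $l$ such that $f'=f^{p^l}$ is supported in $\kk$. The operator on $N_m$ attached to $\xi(f')$ sends $1\otimes y$ to $1\otimes f'_my$. Since $f'\in J_l$, this gives $u(\xi(f'))\ge p^l$. Hence $v(\eta(f))\ge1$, and lemma~\ref{crit} applies. \qed

\subsection{Proof of corollary~\ref{onto}}

By theorem~\ref{main}, it is enough to prove the next lemma.

\begin{lem}
Every $P\in\mathcal A(C)$ is the characteristic polynomial of a Higgs field.
\end{lem}

\begin{proof}
We may assume that $F$ is a field. Let $X_F=X\otimes F$, and let $\mathcal L$ be the pullback of $\OO(1)$, so that $H^0(\mathcal L^d)=F\otimes B^{\varphi=p^d}$. By \cite{FF}, $X_F$ is a regular curve whose closed points have degree $1$ and algebraically closed residue field. Its line bundles are classified by their degree, those of negative degree have no sections, and $H^0(\OO)=F$, $H^1(\OO)=0$.

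As $X_F$ is normal, the monic irreducible factors of $P$ over the function field have global sections as coefficients. Using block diagonal matrices, we may thus assume that $P$ has non-zero discriminant. Choose $t\in H^0(\mathcal L)$ whose divisor $Z$ is reduced and avoids the zeros of the discriminant. On $Z$ we have $P=\prod(T-\tau_i)$, where the $\tau_i$ are sections of $\mathcal L|_Z$ which are distinct at each point. The map $H^0(\mathcal L)\to H^0(\mathcal L|_Z)$ is surjective.

Consider matrices $\xi$ whose diagonal entries lift the $\tau_i$, whose subdiagonal entries equal $t$, and which vanish below the subdiagonal. They satisfy $h(\xi)\equiv P$ modulo $t$. Adding $u$ to the entry $(i,i+j)$ changes $h(\xi)$ by $-ut^jg_{i,j}$, where $g_{i,j}$ is monic of degree $n-j-1$ and
$$g_{i,j}\equiv\prod_{l\notin[i,i+j]}(T-\tau_l)\pmod t.$$
For fixed $j$, the reductions of the $g_{i,j}$, for $1\le i\le n-j$, form a basis of the polynomials of degree $<n-j$ on $Z$. Indeed, the matrix of their values at $\tau_1,\dots,\tau_{n-j}$ is triangular and invertible.

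Suppose that $P-h(\xi)=t^jQ$ with $1\le j\le n$. Then $Q$ has degree $\le n-j$, and its coefficient of $T^{n-j}$ lies in $F$. We make this coefficient zero by adding an element of $Ft$ to the entry $(1,j)$. We then make $Q$ divisible by $t$ by changing the entries $(i,i+j)$. After the step $j=n$ we have $h(\xi)=P$.
\end{proof}

\subsection{Proof of theorem~\ref{MM}}

Here $M$ is finitely generated over $\zp[[K]]$. Fix an irreducible algebraic representation $V$ of $G$ over $\overline{\mathbb Q}_p$. For $y:R\to\overline{\mathbb Z}_p$, let $\pi_y$ be the space of continuous maps $M\to V$ which are $R$-linear via $y$ and equivariant for some open subgroup. It is a smooth representation of $G$. The point $y$ is classical of the weight corresponding to $V$ when $\pi_y\ne0$. In this case, let $j(y)$ be the least $j\ge0$ with $\pi_y^{K_j}\ne0$. For each $j$, only finitely many $y$ have $j(y)\le j$, since $\Hom^{\rm cont}_{K_j}(M,V)$ is finite dimensional.

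Suppose that infinitely many of these points kill $I$. Choose a sequence $y_i$ among them with $j_i=j(y_i)\to\infty$, and put $c_i=\lfloor j_i/2\rfloor$. The map $X\mapsto\exp(p^{j_i}X)$ identifies $p^{-c_i}\kk/\kk$ with $K_{j_i-c_i}/K_{j_i}$. Choose an eigenvector $e_i\in\pi_{y_i}^{K_{j_i}}$ for this abelian group. Fix an isomorphism $\psi:\qp/\zp\cong\mu_{p^\infty}$. There is $Y_i\in\Hom(\kk,\zp)$ such that
$$e_i\circ g=\psi(Y_i(X))\;g\circ e_i\qquad\text{for }g=\exp(p^{j_i}X),\ X\in p^{-c_i}\kk.$$
Passing to a subsequence, we may assume that $Y_i$ tends to some $Y\in\g^*=M_n(F)$.

We claim that $Y$ is not nilpotent. Otherwise $0$ lies in the closure of its orbit, so there is $g\in G$ with $Y(\Ad(g)\kk)\subset p\zp$. For $i\gg0$ the same holds for $Y_i$, and $p^{-1}\Ad(g)\kk\subset p^{-c_i}\kk$. Then $e_i$ is fixed by $gK_{j_i-1}g^{-1}$, which contradicts the minimality of $j_i$.

Choose a $K$-stable lattice $V^0$ in $V$. For $i\gg0$, the group $K_{j_i-c_i}$ acts trivially on $V^0/p$. Scale $e_i$ so that it maps $M$ into $V^0$ and one of its coordinates takes a unit value. Reducing this coordinate gives $u_i:\overline M\to\overline{\mathbb Z}_p/p$. For $f=\sum r_l[X_l]\in R^\flat[\g]$ and $i\gg0$ we have
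$$u_i\circ f_{j_i}=\eta_i(f)\,u_i,\qquad\text{where }\eta_i(f)=\sum_l y_i\bigl(r_l^{p^{j_i}}\bigr)\,\psi(Y(X_l)).$$
The map $u_i$ kills $I(K_{j_i})\overline M$. So if $f\in J_0$, then $\eta_i(f)=0$ for $i\gg0$.

Let $C^\sharp$ be a complete algebraically closed field containing the metric ultrapower of $\overline{\mathbb Q}_p$ along a non-principal ultrafilter. The $\eta_i$ define a ring homomorphism $R^\flat[\g]\to\OO_{C^\sharp}/p$. It kills $J_0$ and all $p$-power roots of elements of $I$. Since $R^\flat[\g]$ is perfect, it lifts to $\eta:R^\flat[\g]\to\OO_C$, where $C$ is the tilt of $C^\sharp$. By lemma~\ref{crit}, $\eta=\eta_{x,\xi}$ with $\xi\in\Sing_x(M)$, and $x$ kills $I$.

By construction $\xi(X)=\epsilon^{Y(X)}$, where $\epsilon=(\psi(p^{-l}))_{l\ge0}\in\OO_C$. In other words $\xi=tY$, with $t=\log[\epsilon]\ne0$. Theorem~\ref{main}(i) gives $P_x=\det(T-tY)$. As $Y$ is not nilpotent, this polynomial is isotrivial, contrary to the hypothesis. \qed

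\end{document}
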